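\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{definition} \newtheorem{defn}{Definition}[section]
\theoremstyle{plain} \newtheorem{thm}[defn]{Theorem}
\theoremstyle{plain} \newtheorem{propn}[defn]{Proposition}
\theoremstyle{plain} \newtheorem{lemma}[defn]{Lemma}
\theoremstyle{plain} \newtheorem{cor}[defn]{Corollary}
\theoremstyle{plain} \newtheorem{fact}[defn]{Fact}
\theoremstyle{plain} \newtheorem*{claim}{Claim}
\theoremstyle{definition} \newtheorem*{ex}{Example}
\theoremstyle{remark} \newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rbar}{\bar{\mathbb{R}}}
\newcommand{\Rexp}{\mathbb{R}_{\exp}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\Ranexp}{\mathbb{R}_{\mathrm{an},\exp}}
\newcommand{\F}{\mathcal{F}}
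\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}

\title{Model Completeness for Unrestricted Pfaffian Functions of One Variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Wilkie proved in \cite{rexp} that model completeness holds for the real exponential field and, with suitable constants, for expansions of the real field $\Rbar$ by Pfaffian chains restricted to a compact box. He later showed that unrestricted chains generate o-minimal structures (\cite{complement}), by a method which leaves open whether they are model complete. Jones and Wilkie (\cite{lpb}) derived a detailed description of the definable functions from model completeness, but had to build it into their definition of a locally polynomially bounded structure.

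Here we settle the problem for functions of one variable. We prove that \emph{for every Pfaffian chain $f_1,\ldots,f_r$ on $\R$, the structure $\la\Rbar,\exp,f_1,\ldots,f_r\ra$, with the real numbers named, is model complete}. So is the expansion of $\Rbar$ by all Pfaffian functions on $\R$. The triangular shape of the equations is needed only for o-minimality: our main result, Theorem \ref{main}, says that \emph{every o-minimal expansion of the real exponential field by smooth differentially algebraic functions of one variable is model complete}, once their derivatives and the real constants are in the language. We also show that this fails for a Pfaffian chain in two variables, even if all restricted analytic functions are added. We do not decide whether the expansion by all Pfaffian functions of all arities is model complete.

The earlier general results on unrestricted Pfaffian functions enlarge the language a great deal. Gabrielov (\cite{gabrielov}) adds limits of definable families, and Lion and Speissegger (\cite{nested}) add all nested Rolle leaves. The theorems of \cite{dmm94} and \cite{vdDSp} concern the expansion of a polynomially bounded structure by $\exp$, and Rolin, Sanz and Sch\"afke (\cite{rss}) treat certain quasianalytic solutions of differential equations over $\Ran$. On the negative side, we recall an announcement by van Hille, Jones, Kirby and Speissegger of a Pfaffian chain whose expansion of $\Rbar$ is not model complete. We have not seen their argument and claim no priority for the existence of such a chain.

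The difficulty lies in limits at infinity of implicitly defined curves which depend on parameters. As in \cite{kirby}, we detect implicit definability by derivations, and so we must extend a derivation from the parameters to germs at infinity. The theorems of Aschenbrenner, van den Dries and van der Hoeven (\cite{adh}) give these germs transseries expansions, on which a derivation can act coefficientwise. But such expansions are not unique, and most of them are of no use. The main new step, Theorem \ref{embedding}, produces expansions which commute with differentiation in the parameters.

\section{Derivations and existential sets}\label{derivations}

\begin{defn}
A smooth function $f:\R\to\R$ is \emph{differentially algebraic} if $P(x,f(x),\ldots,f^{(r)}(x))$ vanishes identically for some $r$ and some nonzero real polynomial $P$.
\end{defn}

Until the end of Section \ref{mc} we fix a set $\F$ of such functions which contains $\exp$ and is closed under differentiation. We let $\cR$ be the expansion of $\Rbar$ by the functions in $\F$ and by all real constants, and we assume that $\cR$ is o-minimal. A subset of $\R^n$ is \emph{existential} if an existential formula defines it in $\cR$.

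\begin{ex}
Let $f_1,\ldots,f_r:\R\to\R$ be a Pfaffian chain, so that $f_i'$ is a real polynomial in $x,f_1,\ldots,f_i$. Let $\F$ consist of $\exp$, the $f_i$ and their derivatives. Then $\cR$ is o-minimal by \cite{complement}. The derivatives are given by terms in the $f_i$, so they add no existential sets. The error function, $\int_0^x\exp(e^s)\,ds$ and the polylogarithms $\mathrm{Li}_k(-e^x)$ all belong to such chains.
\end{ex}

All derivations in this paper vanish on $\R$. A derivation $\delta$ of an elementary extension $N$ of $\cR$ \emph{respects} $\F$ if $\delta(f(x))=f'(x)\delta x$ for all $f\in\F$ and $x\in N$. A derivation of an exponential field is \emph{exponential} if $\delta e^x=e^x\delta x$ for all $x$.

There is a stronger notion. Let $\mathcal S$ be an o-minimal expansion of $\Rbar$ and $N$ an elementary extension of it. A derivation $\epsilon$ of $N$ is \emph{compatible with} $\mathcal S$ if $\epsilon(g(a))=\nabla g(a)\cdot\epsilon a$ whenever $g$ is definable over $\R$ and $C^1$ near $a$. Such a derivation can be prescribed freely on a basis of $N$ over $\R$ for definable closure, and is determined by these values. Compatible derivations are closed under linear combinations and comm\-ut\-ators (see \cite{fk}, Section 2). We will often use the following consequence of reduced echelon form: a subspace of $N^n$ which is stable under a set of derivations has a basis with entries in their common kernel.

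Let $N$ be an elementary extension of $\cR$, let $f\in\F$ and let $a\in N\setminus\R$. Take an irreducible relation of least order over $\R$ among $a,f(a),f'(a),\ldots$. By o-minimality there is an open interval $I\ni a$, defined over $\R$, on which this relation holds and its derivative in the last variable does not vanish. Differentiating, we see that for all large $s$ the map $y=\la f,\ldots,f^{(s)}\ra$ satisfies
\begin{equation}\label{ode}
\frac{dy}{dx}=R(x,y)\qquad\textrm{on }I,
\end{equation}
where $R$ is a rational map over $\R$ which is regular at every point of the graph of $y|_I$.

Given a finite set $\F_0\subseteq\F$ and $z\in N^m$, let $J(z)$ be the field generated over $\R$ by the $z_i$ and all the $f^{(j)}(z_i)$ with $f\in\F_0$. By (\ref{ode}), for large $s$ it is generated by the finite tuple $w(z)$ of those generators for which $j\le s$. A derivation $\delta$ from $J(z)$ into an extension field is \emph{admissible} if
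$$
\delta(f^{(j)}(z_i))=f^{(j+1)}(z_i)\,\delta z_i\qquad\textrm{for all }i,j\textrm{ and }f\in\F_0.
$$
Admissible derivations correspond to the solutions $\delta w(z)$ of a system of linear equations over $J(z)$. A \emph{basic function} is a real polynomial in $w(z)$. By the usual introduction of new variables, each existential set is a projection of the zero set of a basic function, for some $\F_0$.

\begin{lemma}\label{flow}
Let $g$ be a basic function and let $z\in N^m$ be a zero of $g$. Suppose that $\delta:J(z)\to J(z)$ is admissible, that $\delta z_i=0$ for $i<p$, and that $\delta z_p\ne0$. Then for every $s$ sufficiently near $z_p$ there is a zero $\tilde z\in N^m$ of $g$ with $\tilde z_i=z_i$ for $i<p$ and $\tilde z_p=s$.
\end{lemma}

\begin{proof}
Let $V$ be the algebraic locus of $w(z)$ over $\R$. The polynomial defining $g$ vanishes on $V$, and $\delta$ defines a rational vector field $\xi$ on $V$. Choose a nonempty Zariski open set $V^\circ$ of smooth points of $V$ on which $\xi$ and the maps $R$ in (\ref{ode}) are regular, and on which the $z_p$-component of $\xi$ does not vanish. For each nonreal coordinate $x$ of $z$ and each corresponding block $y$ of $w(z)$, admissibility gives $\xi y=R(x,y)\,\xi x$ on $V^\circ$. The remaining coordinates are constant on $V$.

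Now let $z^0$ be a real point with $w(z^0)\in V^\circ$ whose coordinates lie in the relevant intervals $I$. By uniqueness of solutions of (\ref{ode}), the trajectory of $\xi$ through $w(z^0)$ has the form $\tau\mapsto w(z(\tau))$ for small $\tau$. So the conclusion holds for $z^0$. This is a first order statement, and hence it holds for $z$.
\end{proof}

Let $L$ be an elementary extension of $\cR$ and let $H$ be the field of germs at $+\infty$ of $L$-definable functions. It is an elementary extension of $L$, generated by the germ $t$ of the identity. We write $\partial a$ or $a'$ for $da/dt$, and $a\prec1$ if $a$ tends to $0$.

\begin{lemma}\label{rigid}
Let $A\subseteq\R^{n+1}$ be existential, let $b\in L^n$ and let $c\in L$ be a boundary point of the fibre $A_b$. Then there are $\F_0$ and a tuple $z=\la b,t,c^*,\ldots\ra$ in $H$, with $c^*-c\prec1$, such that no nonzero admissible derivation of $J(z)$ vanishes on $b$ and $t$. Moreover $J(z)$ is closed under $\partial$.
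\end{lemma}

\begin{proof}
Write $A$ as the projection of the zero set of a basic function $g_0(b,s,x)$, and put
$$
g(b,t,s,x,x_0)=g_0(b,s,x)^2+(s^2+|x|^2+x_0^2-t)^2.
$$
The sets $A_b^t=\{s:\exists x,x_0\ (g=0)\}$ are closed and bounded, increase with $t$ and have union $A_b$. Every interval around $c$ contains a point outside $A_b$ and, for large $t$, a point of $A_b^t$. So the boundary point of $A_b^t$ nearest to $c$ (the smaller, if there are two) tends to $c$. Let $c^*$ be its germ. Working in $H$, let $\la x,x_0\ra$ be the lexicographically least zero of $g(b,t,c^*,\cdot,\cdot)$, and put $z=\la b,t,c^*,x,x_0\ra$.

If some nonzero admissible derivation vanishes on $b,t$, then by linear algebra there is one with values in $J(z)$. Apply Lemma \ref{flow} to the first coordinate of $z$ on which it does not vanish. If that coordinate is $c^*$, then $c^*$ is interior to $A_b^t$. Otherwise $\la x,x_0\ra$ is not least. Both are impossible.

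It follows that $\partial$ is the only admissible derivation with $\partial b=0$ and $\partial t=1$. As the unique solution of a linear system over $J(z)$, it takes values in $J(z)$.
\end{proof}

\begin{propn}\label{criterion}
Suppose that, for all $L,A,b,c$ as in Lemma \ref{rigid}, every derivation of $L$ which respects $\F$ and vanishes on $b$ also vanishes on $c$. Then $\cR$ has a model complete theory.
\end{propn}

\begin{proof}
Fix such $L,A,b,c$. By hypothesis, in the space $\Omega_{L/\R}$ of K\"ahler differentials, $dc$ is a linear combination of the $db_i$ and of finitely many forms $df(x_j)-f'(x_j)\,dx_j$ with $f\in\F$. The same is then true in $\Omega_{J(b,c,x)/\R}$, for a suitable $\F_0$. This gives an identity between regular forms on a smooth Zariski open subset $V^\circ$ of the locus of $w(b,c,x)$. The existential set
$$
\{\la\tilde b,\tilde c\ra:\exists\tilde x\ \ w(\tilde b,\tilde c,\tilde x)\in V^\circ\}
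$$
contains $\la b,c\ra$. Its fibres over $\R^n$ are finite. For otherwise definable choice would give a $C^1$ curve of witnesses along which $\tilde b$ is constant and $\tilde c$ is not, contrary to the identity. By compactness there is therefore an existential set $Z$ with finite fibres such that $Z_b$ contains the boundary of $A_b$ for all $b\in\R^n$.

We now show, by induction on $n$, that complements of existential subsets of $\R^n$ are existential. The case $n=0$ is trivial. Let $A,Z\subseteq\R^{n+1}$ be as above. The numbers $|Z_b|$ are bounded. The sets $\{b:|Z_b|\ge q\}$ are existential, and so by induction are the sets $B_q=\{b:|Z_b|=q\}$. Over $B_q$, the graphs of the $q$ functions enumerating $Z_b$ are existential, and so are the $q+1$ bands which they bound. The fibre over $b$ of one of these pieces is either contained in $A_b$ or disjoint from it. The set of $b$ for which it is contained in $A_b$ is existential, since it suffices that the two meet. By induction the set of the other $b\in B_q$ is existential as well. Hence so is the complement of $A$.
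\end{proof}

\section{Transseries with varying coefficients}\label{transseries}

We recall some terminology from \cite{adh}. Let $K$ be an ordered differential field with constant field $C$. Write $a\preceq b$ if $|a|\le c|b|$ for some $c\in C$, and $a\prec b$ if $b\not\preceq a$. Write $a\asymp b$ if $a\preceq b\preceq a$, and $a\sim b$ if $a-b\prec b$. Put $a^\dagger=a'/a$. Then $K$ is an \emph{$H$-field} if $a'>0$ whenever $a>C$, and every $a\preceq1$ is the sum of a constant and an element $\prec1$. The field $H$ of Section \ref{derivations} is an example. In any $H$-field,
\begin{equation}\label{dv}
a\preceq1,\quad 0\ne b\not\asymp1\quad\Longrightarrow\quad a'\prec b^\dagger.
\end{equation}
Extensions and embeddings of $H$-fields preserve the order, the derivation and $\preceq$. An $H$-field is \emph{Liouville closed} if it is real closed and each element is both a derivative and a logarithmic derivative. We call it \emph{closed} if it is also $\omega$-free and newtonian. The last notion is recalled in Section \ref{embeddings}, while $\omega$-freeness serves only as a hypothesis for the results we quote. An extension is \emph{tight} if it is differentially algebraic and has no new constants.

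\begin{fact}[\cite{adh}, 13.6.1, 14.5.10, 16.0.3 and 16.2.3]\label{closure}
Let $K$ be an $\omega$-free $H$-field with real closed constant field. Every tight extension of $K$ is $\omega$-free. There is a closed tight extension of $K$ which embeds over $K$ into every closed extension of $K$. A closed $H$-field has no proper tight extension. The theory of closed $H$-fields is model complete.
\end{fact}

It follows that \emph{every} tight extension of $K$ embeds over $K$ into every closed extension of $K$. Indeed, it is contained in a closed tight extension, and this must coincide with a copy of the one provided by the Fact.

Now let $k$ be an elementary extension of $\Rexp$. We recall the field $\T_k$ of logarithmic-exponential series over $k$ from \cite{dmm01}. Let $\E_0$ be the Hahn field of series $\sum_{r\in k}c_rt^r$ with $c_r\in k$, where $t>k$, and let $A_0$ consist of the series involving only $r>0$. Let $\E_{n+1}$ be the Hahn field of series $\sum_{a\in A_n}f_ae^a$ with $f_a\in\E_n$, and let $A_{n+1}$ consist of those involving only $a>0$. With $\ell_0=t$ and $\ell_{m+1}=\log\ell_m$, the field $\T_k$ is the directed union of the fields $\E_n\circ\ell_m$. The logarithm of a positive element of $\E_n$ lies in $\E_n+k\ell_1$. By construction,
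\begin{equation}\label{generate}
\T_k\textrm{ is generated as a field by }k,\ t,\ \exp,\ \log\textrm{ and infinite sums,}
\end{equation}
each sum being taken in one of the Hahn fields $\E_n\circ\ell_m$.

With $\partial=d/dt$, the field $\T_k$ is a Liouville closed $H$-field with constant field $k$. For each $s>k$ in $\T_k$, composition $g\mapsto g\circ s$ is a $k$-automorphism of the ordered exponential field $\T_k$, which preserves infinite sums and obeys the chain rule (\cite{dmm01}, Sections 3--6). The fields $\E_n\circ\ell_n$ are spherically complete $H$-subfields, grounded in the sense of \cite{adh}, with union $\T_k$. So $\T_k$ is closed, by 11.7.15 and 15.0.1 there.

\begin{lemma}\label{hat}
Each exponential derivation $\delta$ of $k$ extends to an exponential derivation $\hat\delta$ of $\T_k$, vanishing on all the $\ell_m$, with the following properties.
\begin{enumerate}
\item[(i)] The map $\delta\mapsto\hat\delta$ is $k$-linear. If $k_0$ is an elementary substructure of $k$, then $\hat\delta|_{\T_{k_0}}$ depends only on $\delta|_{k_0}$.
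\item[(ii)] If $g\prec1$, then $\hat\delta g\prec1$.
\item[(iii)] $\hat\delta$ commutes with $\partial$, and $\hat\delta(g\circ s)=(\hat\delta g)\circ s+(g'\circ s)\,\hat\delta s$.
\item[(iv)] Let $\cE$ be a set of exponential derivations of $k$, and suppose that $\delta$ vanishes on their common kernel. If $\hat\epsilon g=0$ for all $\epsilon\in\cE$, then $\hat\delta g=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\hat\delta:\E_n\to\E_n\oplus\E_n\ell_1$ recursively by
$$
\hat\delta\sum c_rt^r=\sum(\delta c_r+c_r\,\delta r\,\ell_1)t^r,\qquad
\hat\delta\sum f_ae^a=\sum(\hat\delta f_a+f_a\hat\delta a)e^a.
$$
By induction on $n$, this is a derivation which preserves infinite sums and satisfies (i) and (ii). An element of $\E_n$ is a sum of elements of $A_0,\ldots,A_n$, a constant and an element $\prec1$, and the rule $\hat\delta e^g=e^g\hat\delta g$ holds for each summand. We transport the definition to $\E_n\circ\ell_m$. The definitions for $m$ and $m+1$ agree, since the latter also satisfies the recursion defining the former.

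For each identity in (iii), the elements $g$ on which it holds form a field which contains $k$ and $t$ and is closed under $\exp$, $\log$ and infinite sums. So (iii) follows from (\ref{generate}).

It suffices to prove (iv) for $g\in\E_n+k\ell_1$, and we use induction on $n$. If $g=c\ell_1+\sum c_rt^r$, the hypothesis says that every $\epsilon\in\cE$ vanishes on $c$, on the $c_r$, and on those $r$ with $c_r\ne0$. So $\hat\delta g=0$. For the induction step write $g=g_0+\sum_{a\ne0}f_ae^a$, where $g_0\in\E_n+k\ell_1$. Each $\hat\epsilon$ vanishes on $g_0$ and on each term $f_ae^a$ separately. If $f_a\ne0$, it thus vanishes on $a+\log|f_a|\in\E_n+k\ell_1$. By induction $\hat\delta$ vanishes on these elements and on $g_0$, hence on $g$.
\end{proof}

\section{Embeddings which respect parameters}\label{embeddings}

Let $L$ be an elementary extension of $\Rexp$. The $H$-subfield $L_{\log}=L(\ell_0,\ell_1,\ldots)$ of $\T_L$ is $\omega$-free (\cite{adh}, 11.7.15). In this section $F$ is a real closed tight extension of $L_{\log}$, and $F^*$ is a closed tight extension of $F$.

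\begin{defn}
Let $L_{\log}\subseteq K\subseteq M$ be $H$-fields. A \emph{variation} is a derivation $\epsilon:K\to M$ which commutes with $\partial$, vanishes on all the $\ell_n$, and satisfies $\epsilon a\prec1$ whenever $a\prec1$.
\end{defn}

A variation maps constants to constants, and so $\epsilon a\preceq1$ whenever $a\preceq1$. The derivations $\hat\delta$ are variations. We will show that, after a suitable embedding, there are essentially no others on $F$.

Put $\partial_n=\ell_0\cdots\ell_n\,\partial$. Variations commute with $\partial_n$, and $\partial_na\prec1$ for $a\preceq1$, by (\ref{dv}). A nonzero differential polynomial $P(Y)$ can be rewritten as a polynomial in $Y,\partial_nY,\partial_n^2Y,\ldots$. Let $|P|_n$ be the largest absolute value of its coefficients in this form, and call a term \emph{dominant} if its coefficient is $\asymp|P|_n$. The largest degree of a dominant term is independent of $n$ for large $n$, and is called the \emph{Newton degree} of $P$. This agrees with the definition in \cite{adh}, Section 11.1, provided that each positive infinite element exceeds some $\ell_n$. That is so in $\T_k$, and also in $F^*$, which embeds in $\T_L$ over $L_{\log}$. The field is \emph{newtonian} if every $P$ of Newton degree $1$ has a zero $\preceq1$.

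We write
$$
dP_a(Y)=\sum_j\frac{\partial P}{\partial Y^{(j)}}(a)\,Y^{(j)},
$$
and $P^\epsilon$ for the result of applying $\epsilon$ to the coefficients of $P$. We say that $Q$ is \emph{simpler} than $P$ if the triple consisting of its order, its degree in its highest derivative and its total degree is lexicographically smaller. An extension is \emph{immediate} if each of its nonzero elements is $\sim$ an element of the smaller field. Finally, $K\la a\ra=K(a,a',\ldots)$.

\begin{lemma}\label{steps}
Let $K$ be a real closed differential field with $L_{\log}\subseteq K\subsetneq F^*$. Then there is an $a\in F^*\setminus K$ of one of the following two kinds.
\begin{enumerate}
\item[(I)] The extension $K\la a\ra$ is immediate. There are a simplest nonzero differential polynomial $P$ over $K$ with $P(a)=0$, and well-ordered sequences $a_\rho\in K$ and $\fm_\rho\in K^\times$ without last terms, such that $a-a_\rho\asymp\fm_\rho$ and $\fm_\sigma\prec\fm_\rho$ for $\sigma>\rho$. For large $\rho$, the Newton degree of $P(a_\rho+\fm_\rho Y)$ is $1$. For each simpler $Q\ne0$ over $K$, that of $Q(a_\rho+\fm_\rho Y)$ is $0$ for large $\rho$.
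\item[(II)] We have $\partial K=K$, $a>0$ and $a^\dagger\in K$, and no element of $K$ is $\asymp a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact \ref{closure}, $K$ is $\omega$-free but not closed. Suppose first that it is not newtonian; the numbers in this paragraph refer to \cite{adh}. By 14.0.1, $K$ has a proper immediate differentially algebraic extension. So there is a divergent pseudo-Cauchy sequence $a_\rho$ in $K$ with a minimal differential polynomial $P$. By 11.4.8, 11.4.13 and 10.5.8, it has a pseudolimit $a$ generating an immediate $H$-field extension, with $P$ as a minimal annihilator. Put $\fm_\rho=a_{\rho+1}-a_\rho$. The assertion about $Q$ is contained in 11.4.12 and 11.4.13, and the assertion about $P$ is 14.5.1. The extension is tight, so it embeds in $F^*$ over $K$.

Now suppose that $K$ is newtonian. Then $\partial K=K$ (\cite{adh}, 14.2.2). As $K$ is not Liouville closed, there is a positive $a\in F^*\setminus K$ with $a^\dagger\in K$. If $a$ is $\asymp$ an element of $K$ then, dividing by a suitable such element, we may assume that $a\sim1$. By (\ref{dv}) we can write $a^\dagger=h'$ with $h\in K$ and $0\ne h\prec1$. Put $\fn=|h|^{1/2}$. Since $h'\prec\fn'$, the polynomial $(\fn Y)'-h'(1+\fn Y)$ has Newton degree $1$. If $y\preceq1$ is a zero of it in $K$, then $a/(1+\fn y)$ is a constant, contradicting $a\notin K$.
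\end{proof}

In case (I), each element of $K\la a\ra$ is a quotient $Q_1(a)/Q_2(a)$ with $Q_1,Q_2$ simpler than $P$. The condition on $Q$ says that for large $\rho$, and then for large $n$,
\begin{equation}\label{unit}
Q(a_\rho+\fm_\rho Y)=Q(a_\rho)(1+S(Y)),\qquad |S|_n\prec1.
\end{equation}

\begin{propn}\label{extend}
Every variation $F\to F$ extends to a variation $F^*\to F^*$.
\end{propn}

\begin{proof}
Take a maximal extension to a variation $\epsilon:K\to F^*$ with $K$ real closed. Suppose that $K\ne F^*$, and let $a$ be given by Lemma \ref{steps}.

\emph{Case I.} The extensions of $\epsilon$ to derivations $K\la a\ra\to F^*$ commuting with $\partial$ correspond to the solutions $\epsilon a$ of the linear differential equation
$$
dP_a(Y)+P^\epsilon(a)=0.
$$
If there are any, they form a finite dimensional affine space over $L$. Put $b_\rho=(a-a_\rho)/\fm_\rho$, and let $X_\rho$ be the affine subspace of those extensions for which $\epsilon b_\rho\preceq1$. If $\sigma>\rho$ then $b_\rho=\alpha+\beta b_\sigma$ with $\alpha,\beta\preceq1$ in $K$, and so $X_\sigma\subseteq X_\rho$.

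We claim that $X_\rho\ne\emptyset$ for large $\rho$. Let $G(Y)=P(a_\rho+\fm_\rho Y)$ and $b=b_\rho$. The equation for $\epsilon b$ is $dG_b(Y)+G^\epsilon(b)=0$. As $G$ has Newton degree $1$ and $b\preceq1$, we have $|dG_b|_n\asymp|G|_n$ for large $n$. Write $G=|G|_nG_0$. Since $G_0(b)=0$, we get $G^\epsilon(b)=|G|_nG_0^\epsilon(b)\preceq|G|_n$. So the equation for $\epsilon b$ has Newton degree $1$, and has a solution $\preceq1$ in $F^*$. This proves the claim.

A decreasing chain of nonempty finite dimensional affine spaces has a common point, so we may choose an extension lying in every $X_\rho$. For $S$ as in (\ref{unit}) we then have $S(b_\rho)\prec1$ and $\epsilon(S(b_\rho))\prec1$. Thus every element of $K\la a\ra$ has the form $yU$ with $y\in K$, $U\sim1$ and $\epsilon U\prec1$. Hence the extension is a variation on $K_1=K\la a\ra$.

\emph{Case II.} Write $a^\dagger=g'$ with $g\in K$, and let $K_1=K(a^q:q\in\Q)$. Setting $\epsilon a=a\,\epsilon g$ gives an extension to $K_1$ which commutes with $\partial$. Consider $z=ya^q\prec1$ with $y\in K^\times$, and write $z^\dagger=h'$ with $h\in K$. By (\ref{dv}), $h\succ1$. The element $\epsilon z/z-\epsilon h$ is a constant, and $\epsilon(1/h)\prec1$, so $\epsilon z\preceq zh^2$. But $(zh^2)^\dagger=h'(1+2/h)\sim z^\dagger<0$, and so $zh^2\prec1$. Thus $\epsilon z\prec1$. Every nonzero element $\prec1$ of $K_1$ has the form $z(1+\sum z_i)/(1+\sum\tilde z_j)$, with $z,z_i,\tilde z_j$ of this shape. So again we have a variation.

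In both cases $K_1$ has divisible value group and residue field $L$, so its real closure is its henselization. The valuation ring of the henselization is a union of local rings of rings $\mathcal O[x]$, where $\mathcal O$ is the valuation ring of $K_1$, and $x\preceq 1$ is a root of some $p\in\mathcal O[X]$ with $p'(x)\asymp1$. Its maximal ideal is generated by that of $\mathcal O$. As $\epsilon x=-p^\epsilon(x)/p'(x)\preceq1$, the unique extension of $\epsilon$ to the real closure is a variation. This contradicts maximality.
\end{proof}

The next lemma compares the zeros of $P$ with those of its linearization.

\begin{lemma}\label{zeros}
Work in a field $\T_k$. Suppose that $P(y+\fm Y)$ has Newton degree $1$, that $P(a)=0$ with $a-y\preceq\fm$, and that $0\ne u\prec\fm$.
\begin{enumerate}
\item[(i)] If $dP_a(u)=0$, then $P$ has a zero $\tilde a$ with $\tilde a-a\sim u$.
\item[(ii)] If $P(a+u)=0$, then $dP_a$ has a zero $\tilde u\sim u$.
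\end{enumerate}
\end{lemma}

\begin{proof}
If $Q$ is homogeneous of degree $d$ and $0<\fe\prec1$, then
\begin{equation}\label{scale}
\fe^{d+q}|Q|_n\preceq|Q(\fe Y)|_n\preceq\fe^{d-q}|Q|_n\qquad\textrm{for all rational }q>0.
\end{equation}
Indeed, write $\fe=z^M$ with $M$ a large integer. Then $\partial_n^j(z^{\pm M})\preceq z^{\pm M-j}$. Leibniz's rule gives the upper bound, and applied to the inverse substitution it gives the lower bound.

Put $\fe=|u/\fm|$ and write $P(a+uY)=G_1(Y)+G_2(Y)$, where $G_1(Y)=dP_a(uY)$ and all terms of $G_2$ have degree at least $2$. For large $n$, the dominant terms of $P(a+\fm Y)$ are linear. So (\ref{scale}) gives $|G_2|_n\preceq\fe^{1/2}|G_1|_n$. In (i) we have $G_1(1)=0$, and in (ii) we have $G_1(1)=-G_2(1)$. In either case $G_1(1)\preceq\fe^{1/2}|G_1|_n$.

Let $\fn=\fe^{1/4}$. By (\ref{scale}) again, $|G_1(\fn Y)|_n\succeq\fe^{1/3}|G_1|_n$. Hence both $(G_1+G_2)(1+\fn Y)$ and $G_1(1+\fn Y)$ have Newton degree $1$. Their zeros $\preceq1$ give (i) and (ii) respectively.
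\end{proof}

\begin{thm}\label{embedding}
There are an elementary extension $k$ of the exponential field $L$ and an embedding $\iota:F\to\T_k$ over $L_{\log}$ with the following property. Let $\epsilon:F\to F$ be a variation whose restriction to $L$ is compatible with $\Rexp$. Then $\epsilon|_L$ extends to an exponential derivation $\gamma$ of $k$ such that $\iota\circ\epsilon=\hat\gamma\circ\iota$.
\end{thm}

\begin{proof}
By Proposition \ref{extend} we may assume that $F=F^*$. The idea is to make every constant of integration generic. In this proof, independence, generation and compatibility of constants all refer to $\Rexp$.

\begin{claim}
Let $K$ and $a$ be as in Lemma \ref{steps}, and let $\iota:K\to\T_{k_0}$ be an embedding over $L_{\log}$. Then there are an elementary extension $k_1$ of $k_0$, generated by finitely many independent elements $c_1,\ldots,c_m$, and an extension $\iota:K\la a\ra\to\T_{k_1}$, such that the following holds. Let $\zeta_j$ be the compatible derivation $\partial/\partial c_j$ of $k_1$ over $k_0$. If $k$ is an elementary extension of $k_1$ and $\eta:\iota(K\la a\ra)\to\T_k$ is a variation vanishing on $\iota K$, then $\eta(\iota a)$ is a $k$-linear combination of the $\hat\zeta_j(\iota a)$.
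\end{claim}

\begin{proof}
Identify $K$ with its image. By Fact \ref{closure} there is some embedding of $K\la a\ra$ in $\T_{k_0}$ over $K$. Let $y_0$ be the image of $a$.

In case (II), take one new constant $c_1>0$ and put $\iota a=c_1y_0$. This is again an embedding, because no two nonzero terms of a polynomial in $a$ over $K$ are $\asymp$. We have $(\eta(\iota a)/\iota a)'=\eta(a^\dagger)=0$ and $\hat\zeta_1(\iota a)=\iota a/c_1$, as required.

In case (I), let $I=\{u:u\prec\fm_\rho\textrm{ for all }\rho\}$, in whichever field of transseries is being considered. Call $y$ a \emph{root} if $P(y)=0$ and $y-y_0\in I$. By (\ref{unit}), $Q(y)\sim Q(y_0)$ for each root $y$ and each simpler $Q\ne0$. So $a\mapsto y$ defines an embedding over $K$. For a root $y$ put
$$
U(y)=\{u\in I:dP_y(u)=0\}.
$$
The kernel of $dP_y$ has dimension at most the order $r$ of $P$ over the constants, and it has a basis in which no two elements are $\asymp$. By the model completeness in Fact \ref{closure}, this remains a basis when the constant field is extended. Thus $U(y)\setminus\{0\}$ meets at most $r$ classes for $\asymp$, and these classes are unaffected by such extensions.

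We construct roots $y_1,y_2,\ldots$ as follows. Given $y_{j-1}$, choose a nonzero $u_j\in U(y_{j-1})$ which is as large as possible for $\preceq$, subject to $u_j\prec u_{j-1}$ if $j>1$. If there is none, stop. Otherwise adjoin a new independent constant $c_j$, and use Lemma \ref{zeros}(i) to find a root $y_j$ with $y_j-y_{j-1}\sim c_ju_j$.

For $j\le m$ we have $y_m=y_{j-1}+u_j(c_j+z)$ with $z\prec1$. The series $y_{j-1}$ and $u_j$ were chosen before $c_j$ was adjoined, so Lemma \ref{hat} gives
$$
\hat\zeta_jy_m\sim u_j.
$$
Applying $\hat\zeta_j$ to $P(y_m)=0$ shows that $\hat\zeta_jy_m\in U(y_m)$. So the construction stops at some $m\le r$. We put $\iota a=y_m$.

We next show that every nonzero $u\in U(y_m)$ is $\asymp$ some $u_j$. Suppose not. As the construction has stopped, there is a least $j$ with $u\succ u_j$, and $u\prec u_{j-1}$ if $j>1$. By Lemma \ref{zeros}(i) there is a root $y$ with $y-y_m\sim u$, and then $y-y_{j-1}\sim u$. By Lemma \ref{zeros}(ii), $U(y_{j-1})$ has an element $\sim u$. This contradicts the choice of $u_j$. Cancelling leading terms one after another, we conclude that the $\hat\zeta_jy_m$ span $U(y_m)$.

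Finally let $\eta$ be as in the Claim. Then $dP_{y_m}(\eta y_m)=0$. Also $(y_m-a_{\rho+1})/\fm_\rho\prec1$, and so $\eta y_m\prec\fm_\rho$, for every $\rho$. Hence $\eta y_m\in U(y_m)$.
\end{proof}

Start with the real closure $K_0$ of $L_{\log}$, embedded in $\T_L$. Apply the Claim repeatedly, taking the real closure after each step and unions at limit stages. We obtain a chain of fields $K_\alpha$ with union $F$, a field $k$ and an embedding $\iota:F\to\T_k$. The constants introduced along the way form a basis of $k$ over $L$. We identify $F$ with its image.

Given $\epsilon$, we choose the values of a compatible derivation $\gamma$ extending $\epsilon|_L$ on this basis, by recursion. Suppose that its values on the constants introduced before stage $\alpha$ ensure that $\hat\gamma=\epsilon$ on $K_\alpha$. By Lemma \ref{hat}(i), later choices will not affect this. Give the remaining basis elements the value $0$ for the moment. Then $\eta=\epsilon-\hat\gamma$ is a variation vanishing on $K_\alpha$. If $a$ and $c_1,\ldots,c_m$ are introduced at stage $\alpha$, the Claim gives $\eta a=\sum\beta_j\hat\zeta_ja$ with $\beta_j\in k$. Now set $\gamma c_j=\beta_j$ instead. Then $\hat\gamma$ and $\epsilon$ agree on $K_\alpha$ and on $a$. Both commute with $\partial$, so they agree on $K_\alpha\la a\ra$ and on its real closure $K_{\alpha+1}$. This completes the recursion.
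\end{proof}

\section{Model completeness}\label{mc}

We return to the structure $\cR$. Let $L$ be an elementary extension of it, and let $H$ be the field of germs, as in Section \ref{derivations}. Let $F$ consist of the elements of $H$ which are differentially algebraic over $L$. It is a real closed tight extension of $L_{\log}$, and is closed under the functions in $\F$. Let $\cE$ be the set of derivations of $L$ compatible with $\cR$. Their common kernel is $\R$. Each $\epsilon\in\cE$ extends uniquely to a compatible derivation of $H$ with $\epsilon t=0$.

\begin{lemma}\label{true}
This extension restricts to a variation $F\to F$.
\end{lemma}

\begin{proof}
The compatible derivation $[\epsilon,\partial]$ vanishes on $L$ and on $t$, so it is zero. Also $\epsilon\ell_n=0$. If $P$ is a simplest differential polynomial over $L$ vanishing at $a\in F$, then $dP_a(\epsilon a)=-P^\epsilon(a)$ with $dP_a\ne0$, and so $\epsilon a\in F$.

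Suppose that $g(b,t)\prec1$, where $g$ is definable over $\R$ and $b$ is an independent tuple in $L$. We must show that $(\partial g/\partial b_i)(b,t)\prec1$. If not, then by cell decomposition there are a real open box $B$ and real $\kappa,t_0>0$ such that $g(\cdot,t)\to0$ pointwise on $B$, while $g$ is $C^1$ and $|\partial g/\partial b_i|>\kappa$ on $B\times(t_0,\infty)$. This contradicts the mean value theorem.
\end{proof}

The extensions of these derivations to the field $k$ of Theorem \ref{embedding} may have a common kernel larger than $\R$. The next lemma shows that this does no harm. Its proof follows the method of Ax (\cite{ax}). We use Proposition 4 of \cite{rosenlicht}: if $M$ is relatively algebraically closed in $k$, if $\beta_j\in M$ are linearly independent over $\Q$, and if $\sum\beta_j\,du_j/u_j=dv$ in $\Omega_{k/M}$, then $v$ and all the $u_j$ lie in $M$.

\begin{lemma}\label{constants}
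Let $k$ be an elementary extension of the exponential field $L$. Suppose that each $\epsilon\in\cE$ has been extended to an exponential derivation of $k$, and let $C$ be the common kernel of the extensions. Then every exponential derivation $\delta$ of $L$ extends to an exponential derivation of $k$ which vanishes on $C$.
\end{lemma}

\begin{proof}
As $C\cap L=\R$, the fields $L$ and $C$ are linearly disjoint over $\R$. Let $M$ be the relative algebraic closure of $LC$ in $k$. Extend $\delta$ to $M$ by making it zero on $C$, and extend each derivation $\zeta$ of $C$ to $M$ by making it zero on $L$. On $M$, the derivations $\zeta$ commute with $\delta$ and with each $\epsilon$. Their common kernel is $L$.

Put $\lambda_x=de^x/e^x-dx$ for $x\in k$, and let $\delta_1$ be any extension of $\delta$ from $M$ to $k$. We wish to subtract from $\delta_1$ a derivation over $M$ so as to annihilate every $\lambda_x$. By linear algebra, it suffices to show that each relation $\sum_{j=1}^n\beta_j\lambda_{x_j}=0$ in $\Omega_{k/M}$ implies $\sum\beta_j\lambda_{x_j}(\delta_1)=0$.

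Each $\epsilon$ acts on $\Omega_{k/M}$ by $a\,dx\mapsto\epsilon a\,dx+a\,d\epsilon x$, and this action annihilates $\lambda_x$. So the space of relations is stable under $\cE$, and we may assume that $\beta\in C^n$. As $\lambda_x$ is $\Q$-linear in $x$, we may also assume that the $\beta_j$ are linearly independent over $\Q$. Then $u_j=e^{x_j}$ and $\sum\beta_jx_j$ lie in $M$. It now suffices to show that, on the $C$-vector space $W$ of all $\beta\in C^n$ for which $v_\beta=\sum\beta_jx_j$ lies in $M$, the $C$-linear function
$$
\mu(\beta)=\sum\beta_j\frac{\delta u_j}{u_j}-\delta v_\beta
$$
vanishes.

For $\beta\in W$ we have $\epsilon v_\beta=\sum\beta_j\,\epsilon u_j/u_j$. Applying $\zeta$ to this, we find that
\begin{equation}\label{inC}
\zeta v_\beta-\sum\beta_j\frac{\zeta u_j}{u_j}-\sum(\zeta\beta_j)x_j\in C.
\end{equation}
Thus $\zeta\beta\in W$. So $W$ is spanned by real vectors, and we may take $\beta\in\R^n$. The last sum in (\ref{inC}) then disappears, and applying $\delta$ gives $\zeta\mu(\beta)=0$. Hence $\mu(\beta)\in L$.

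Choose an algebraically independent tuple $c$ in $C$ such that $L(c,u,v_\beta)$ has finite degree $d$ over $L(c)$. Let $U_j\in L(c)$ be the norm of $u_j$, and $V\in L(c)$ the trace of $v_\beta$. Taking traces,
$$
d\,\mu(\beta)=\sum\beta_j\frac{\delta U_j}{U_j}-\delta V,\qquad
0=\sum\beta_j\frac{\epsilon U_j}{U_j}-\epsilon V\quad(\epsilon\in\cE).
$$
Here $\delta$ and $\epsilon$ act on the coefficients of rational functions of $c$. Specializing $c$ to a suitable rational point, we may assume that $U_j\in L^\times$ and $V\in L$. The second equation says that $\sum\beta_j\log|U_j|-V$ is real. As $\delta$ is exponential on $L$, the first gives $\mu(\beta)=0$.
\end{proof}

\begin{propn}\label{lift}
Let $\delta$ be a derivation of $L$ which respects $\F$. Then $\delta$ extends to a variation $\hat\delta$, from $F$ into an $H$-field extension, such that $\hat\delta(f(x))=f'(x)\,\hat\delta x$ for all $f\in\F$ and $x\in F$.
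\end{propn}

\begin{proof}
By Theorem \ref{embedding} and Lemma \ref{true}, we may identify $F$ with a subfield of some $\T_k$, and extend each $\epsilon\in\cE$ to $k$, so that $\hat\epsilon=\epsilon$ on $F$. Extend $\delta$ to $k$ by Lemma \ref{constants}, and form $\hat\delta$ as in Lemma \ref{hat}. Let $f\in\F$ and $x\in F$. We may assume that $x\notin\R$.

\emph{Case 1.} The limit of $x$ is infinite or real.

Put $s=|x|$ if the limit is infinite, and $s=1/|x-x_0|$ if it is $x_0\in\R$. Let $y$ be either $x$ or $f(x)$. Then $y$ is the value at $s$ of a function definable over $\R$, so $\epsilon y=(y'/s')\,\epsilon s$ for $\epsilon\in\cE$. In $\T_k$ we can write $y=g\circ s$, and then $y'/s'=g'\circ s$. Lemma \ref{hat}(iii) now shows that $\hat\epsilon g=0$ for all $\epsilon\in\cE$. So $\hat\delta g=0$ by (iv), and $\hat\delta y=(y'/s')\,\hat\delta s$ by (iii). Comparing the two choices of $y$ gives the result.

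\emph{Case 2.} The limit $x_0$ of $x$ lies in $L\setminus\R$.

Take the system (\ref{ode}) at $x_0$, and put $y=\la f(x),\ldots,f^{(s)}(x)\ra$, with limit $y_0$. Then $y'=R(x,y)x'$. Consider the vector
$$
D=\hat\delta y-R(x,y)\,\hat\delta x.
$$
As $\delta$ respects $\F$, we have $\delta y_0=R(x_0,y_0)\,\delta x_0$. So all entries of $D$ are $\prec1$. As $\hat\delta$ commutes with $\partial$,
$$
D'=x'\,\frac{\partial R}{\partial y}(x,y)\,D,
$$
and the matrix here has entries $\preceq1$. If $D\ne0$, an entry $D_i$ of largest absolute value satisfies $D_i^\dagger\preceq x'$, contrary to (\ref{dv}). So $D=0$, and its first entry gives the result.
\end{proof}

\begin{thm}\label{main}
Let $\F$ be a set of smooth differentially algebraic functions $\R\to\R$ which contains $\exp$ and is closed under differentiation. If $\la\Rbar,\F\ra$ is o-minimal, then its theory, with the real numbers named, is model complete.
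\end{thm}

\begin{proof}
We verify the hypothesis of Proposition \ref{criterion}. Let $L,A,b,c$ be as there, and let $\delta$ respect $\F$ and vanish on $b$. Take $z=\la b,t,c^*,\ldots\ra$ from Lemma \ref{rigid}. The field $J(z)$ is finitely generated and closed under $\partial$, so it is contained in $F$. The variation $\hat\delta$ of Proposition \ref{lift} is admissible on $J(z)$ and vanishes on $b$ and $t$. Hence $\hat\delta c^*=0$, and so
$$
\delta c=\hat\delta(c-c^*)\prec1.
$$
But $\delta c$ is a constant, so it is $0$.
\end{proof}

By the Example in Section \ref{derivations}, and the o-minimality of the expansion by all Pfaffian functions (\cite{complement}), we obtain:

\begin{cor}\label{pfaff}
For every Pfaffian chain $f_1,\ldots,f_r$ on $\R$, the structure $\la\Rbar,\exp,f_1,\ldots,f_r\ra$, with the real numbers named, has a model complete theory. So does the expansion of $\Rbar$ by all Pfaffian functions on $\R$.
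\end{cor}

Suppose that the functions in Theorem \ref{main} are analytic, and include the constant functions among them. Their restrictions to bounded intervals are definable in the polynomially bounded structure $\Ran$, and so the results of \cite{lpb}, Section 3, apply. For a Pfaffian chain, each derivative of $f_i$ is bounded by a constant times a power of $1+x^2+\sum f_j^2$, and so those of Section 4 there apply as well. In the terminology of that paper, this gives:

\begin{cor}
If the functions in Theorem \ref{main} are analytic and include the constants, then $\la\Rbar,\F\ra$ is locally polynomially bounded, and its definable functions are piecewise implicitly defined over $\F$. In the structures of Corollary \ref{pfaff}, definable functions also have piecewise controlled derivatives.
\end{cor}

\section{Failure in two variables}

Let $\Phi(x)=\int_0^xe^{-s^2}\,ds$ and
$$
G(u,v)=\Phi(u)+\Phi(v)-\Phi(u+v).
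$$
Then $e^{-u^2},e^{-v^2},e^{-(u+v)^2},G$ is a Pfaffian chain on $\R^2$, and $\la\Ranexp,G\ra$ is o-minimal (\cite{speissegger}). The function $\Phi$ is definable from $G$, since $\Phi(u)=\lim_{v\to+\infty}G(u,v)$. We will show that it is not existentially definable.

Let $\cH$ be the field of germs at $+\infty$ of functions definable in $\Ranexp$. We use two facts. Each element of $\cH$ is obtained from $t$ by applying $\Ran$-definable functions, $\exp$ and $\log$ (\cite{dmm94}), and $\Phi$ is not definable in $\Ranexp$ (\cite{dmm97}).

\begin{lemma}\label{erf}
If $u_1,\ldots,u_n\in\cH$, $\alpha\in\R^n$ and $\sum\alpha_i\Phi(u_i)\in\cH$, then $\sum\alpha_iu_i$ is bounded.
\end{lemma}

\begin{proof}
We may discard the bounded $u_i$ and, as $\Phi$ is odd, assume that the others tend to $+\infty$. If $u_j^2-u_i^2$ is bounded, then so is $u_j-u_i$, and
$$
\Phi(u_j)-\Phi(u_i)=\frac{e^{-u_i^2}}{2u_i}\int_0^{u_j^2-u_i^2}e^{-s}(1+s/u_i^2)^{-1/2}\,ds\in\cH.
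$$
So such terms can be merged. It remains to show that there is no nontrivial relation $h=\sum\alpha_i\Phi(u_i)\in\cH$ in which $u_i^2-u_j^2$ is unbounded whenever $i\ne j$. Take one with $n$ least. Then $n\ge2$, since $\Phi$ is not definable.

We regard differential forms as functionals on the derivations $\rho$ of $\cH$ compatible with $\Ran$, and again put $\lambda_g=de^g/e^g-dg$. The operator $\mathcal L\omega(\rho)=\omega(\rho)'-\omega([\partial,\rho])$ sends $a\,dg$ to $a'\,dg+a\,d(g')$, and annihilates each $\lambda_g$. So the linear relations among the $\lambda_g$ are spanned by real ones. By induction on the construction of $g\in\cH$, the form $dg-g'\,dt$ is a linear combination of forms $\lambda$. Hence we can choose linearly independent $\lambda_{g_j}$ and write
$$
\omega:=dh-\sum_i\alpha_ie^{-u_i^2}du_i=\sum_j\gamma_j\lambda_{g_j},\qquad
\lambda_{-u_i^2}=\sum_j\chi_{ij}\lambda_{g_j},
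$$
with $\gamma_j\in\cH$ and $\chi_{ij}\in\R$. A direct calculation gives $\mathcal L\omega=\sum_i\alpha_i\Phi(u_i)'\lambda_{-u_i^2}$. Thus $\gamma_j$ differs from $\sum_i\alpha_i\chi_{ij}\Phi(u_i)$ by a constant, and so this sum lies in $\cH$. As $n$ is least, $\chi_{ij}$ is independent of $i$. So $\lambda_g=0$ for $g=u_1^2-u_2^2$.

But $g$ is unbounded and $\Ran$ is polynomially bounded, so $e^g$ is not in the $\Ran$-definable closure of $g$. There is therefore a $\rho$ with $\rho g=0$ and $\rho e^g\ne0$, a contradiction.
\end{proof}

\begin{thm}
The graph of $\Phi$ is not existentially definable, with real parameters, in $\la\Ranexp,G\ra$. Hence no reduct of this structure whose language includes $G$ and that of $\Rbar$ is model complete, even with the real numbers named.
\end{thm}

\begin{proof}
Let $N$ be a proper elementary extension of $\la\Ranexp,G\ra$, and let $\cD$ be the space of derivations of $N$ compatible with $\Ranexp$. For $u\in N$ define a functional on $\cD$ by $\theta_u(\delta)=\delta\Phi(u)-e^{-u^2}\delta u$. Any tuple $w$ in $N$ is a generic point of a smooth cell $Y$ definable in $\Ranexp$ over $\R$, and the vectors $\delta w$, for $\delta\in\cD$, make up the tangent space of $Y$ at $w$.

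If $\epsilon$ is compatible with the whole structure, then $\theta_u([\epsilon,\delta])=\epsilon(\theta_u(\delta))$. So the linear relations among the $\theta_u$ are spanned by real ones. Suppose that $\sum\alpha_i\theta_{u_i}=0$ with $\alpha$ real. We claim that $\sum\alpha_iu_i$ is bounded by a real number. Take a cell $Y$ for $w=\la u_i,\Phi(u_i)\ra_i$, with coordinates $\la x_i,y_i\ra_i$. After shrinking $Y$, the form $\sum\alpha_i(dy_i-e^{-x_i^2}dx_i)$ vanishes on it, and so $\sum\alpha_i(y_i-\Phi(x_i))$ is constant on it. By Lemma \ref{erf}, $\sum\alpha_ix_i$ is bounded along every definable germ of a curve in $Y$, and hence on $Y$. This proves the claim.

Choose an infinite $u_0\in N$, and an $\R$-linear map $\kappa:N\to\R$ which vanishes on the convex hull of $\R$ and has $\kappa(u_0)=1$. By the claim and linear algebra, for every finite $S\subseteq N$ there is a $\delta\in\cD$ with $\theta_u(\delta)=\kappa(u)$ for all $u\in S$.

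Suppose that the graph of $\Phi$ is existentially definable. Then it is the projection of a set $X$ given by an $\Ranexp$-formula $\psi(w)$ and finitely many equations $w_l=G(w_i,w_j)$. Take $w\in X$ in $N$ with $\la w_1,w_2\ra=\la u_0,\Phi(u_0)\ra$, and take $\delta$ for the set $S$ of all $w_i$ and $w_i+w_j$. As $\kappa$ is additive, $\delta w$ is annihilated by the differentials of the equations $w_l=G(w_i,w_j)$. It is not annihilated by $dw_2-e^{-w_1^2}dw_1$. The coefficients of all these forms are definable in $\Ranexp$. So by definable choice there are a cell $Y\ni w$ on which $\psi$ holds, and a $C^1$ vector field on $Y$ with the same two properties at every point. The set $X\cap Y$ has a real point. The trajectory through it stays in $X$, while its projection leaves the graph of $\Phi$. This is a contradiction.
\end{proof}

\begin{rmk}
The structure $\la\Rbar,\exp,G\ra$ is o-minimal, the derivatives of its basic functions are given by terms, and their restrictions to bounded boxes generate a polynomially bounded structure. So model completeness is not a consequence of the other conditions in the definition of local polynomial boundedness. The missing function $\Phi$ is itself Pfaffian, however. The example therefore says nothing against model completeness for the language containing all Pfaffian functions of all arities.
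\end{rmk}

\end{document}
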